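\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Steady flows without backflow]{On the validity of the Blasius and Poiseuille laws for steady Navier-Stokes flows without backflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
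We prove that a steady planar Navier-Stokes flow along a flat no-slip wall obeys the classical laminar laws as soon as it has no backflow. For a stream past a stack of flat plates with sharp edges, all such flows converge to the uniform flow, and the drag is of exact order $\sqrt\nu$. If the plates are semi-infinite, the wall shear and the velocity profile converge to those of Blasius. In a straight channel, the only such flow is the Poiseuille flow, at every Reynolds number. We assume no smallness, no spectral condition and no closeness to an approximate solution. The proof is a direct energy method with a nonlinear multiplier.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and main results}
We consider the steady flow past a flat plate $P=(0,\ell)\times\{0\}$, $0<\ell\le\infty$, in the strip $S=\R\times(0,1)$:
\begin{equation}\label{NS}
\left\{\begin{aligned}
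&u\cdot\na u-\nu\Delta u+\na p=0,\quad \dv u=0\quad\text{in }S,\\
&u=0\ \text{ on }P,\qquad u_2=\pa_yu_1=0\ \text{ on }\pa S\setminus\overline P,\\
&\textstyle\int_0^1u_1\,dy=1.
\end{aligned}\right.
\end{equation}
After reflection across the lines $y\in\mathbb Z$, this system describes a unit stream meeting a stack of parallel plates. For $\ell=\infty$ it is the classical entry flow in a channel \cite{VD}. There is no external force, and the data do not depend on $\nu$. We call the endpoints of $P$ the edges.

By a solution of \eqref{NS} we mean a weak solution $u\in H^1_{loc}(\overline S)$ such that
\begin{equation}\label{growth}
\int_{S\cap\{x<X\}}|\na u|^2\le C_u(1+X)\quad\text{for all }X\ge0 .
\end{equation}
No bound on $C_u$ is assumed. Such a solution is analytic in $S$, and smooth in $\overline S$ away from the edges. We write $\tau(x)=\pa_yu_1(x,0)$ for the wall shear.

Prandtl \cite{Pr} and Blasius \cite{Bl} predicted that, as $\nu\to0$, the velocity $u_1$ and the shear $\tau$ are given along the plate by
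\[
U_B(x,y)=F'\Big(\frac y{\sqrt{\nu x}}\Big),\qquad \tau_B(x)=\frac{F''(0)}{\sqrt{\nu x}}.
\]
Here $F'''+\frac12FF''=0$, $F(0)=F'(0)=0$, $F'(\infty)=1$, and $F''(0)\approx0.332$.

The rigorous theory of steady boundary layers starts from a predicted flow and finds a solution near it. For example, Chen, Wu and Zhang \cite{CWZ} do this for shear layers, when the perturbation is small and zero is not an eigenvalue of the linearized operator. Such results give no information on a solution which is not already known to be close to the prediction. Our aim is to find out which solutions obey Prandtl's theory. That theory is intended for flows which do not separate, and we show that no other hypothesis is needed.

\begin{definition}
A solution of \eqref{NS} is \emph{attached} if it has no backflow, that is, if $u_1\ge0$ in $S$.
\end{definition}

Our first result concerns plates of any length.

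\begin{theorem}\label{th1}
Let $0<\ell\le\infty$ and $X\ge1$. There are $\nu_0>0$ and $C$, depending only on $\ell$ and $X$, such that every attached solution of \eqref{NS} with $\nu\le\nu_0$ satisfies
\[
\int_{S\cap\{|x|<X\}}\big(\nu|\na u|^2+u_1|u-e_1|^2+u_2^2\big)\le C\nu^{\frac12},\qquad
\int_{S\cap\{|x|<X\}}|u-e_1|^2\le C\nu^{\frac14}.
\]
If $\ell<\infty$, the drag satisfies $C^{-1}\sqrt\nu\le\nu\int_0^\ell\tau\,dx\le C\sqrt\nu$.
\end{theorem}

The main result identifies the boundary layer.

\begin{theorem}\label{th2}
Let $\ell=\infty$, $X\ge1$ and $\gamma=1/210$. There are $\nu_0>0$ and $C$, depending only on $X$, such that every attached solution of \eqref{NS} with $\nu\le\nu_0$ satisfies
\begin{equation}\label{shear}
\nu\int_0^X|\tau-\tau_B|\,dx+\int_{S\cap\{|x|<X\}}u_2^2\le C\nu^{\frac12+\gamma}.
\end{equation}
In particular, the friction on $(0,X)$ obeys the Blasius law
\[
\nu\int_0^X\tau\,dx=\big(2F''(0)+O(\nu^\gamma)\big)\sqrt{\nu X}.
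\]
Moreover, for all $x\in[X^{-1},X]$ outside a set of measure at most $C\nu^\gamma$,
\begin{equation}\label{profile}
\sup_{0\le y\le1}|u_1(x,y)-U_B(x,y)|\le C\nu^\gamma .
\end{equation}
\end{theorem}

The same method applies to a channel with two no-slip walls, at every viscosity. Let $u_P=(6y(1-y),0)$ be the Poiseuille flow of unit flux.

\begin{theorem}\label{th3}
Let $\nu>0$, and let $J$ be $\R$, $(0,\infty)$ or $(-\infty,0)$. Let $u$ be a smooth solution of the steady Navier-Stokes equations in $J\times[0,1]$, with $u=0$ at $y=0,1$ and $\int_0^1u_1\,dy=1$. Assume that
\begin{equation}\label{between}
0\le\int_0^yu_1(x,y')\,dy'\le1\quad\text{in }J\times[0,1],
\end{equation}
which is the case if $u_1\ge0$.
\begin{enumerate}
\item If $J=\R$, then $u=u_P$.
\item If $J$ is a half-line, then $u-u_P$ belongs to $H^1$ on $\{x\in J:|x|>1\}\times(0,1)$, with a norm bounded in terms of $\nu$ alone.
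\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{th3} needs no condition at infinity. It covers periodic flows of any period and any amplitude.

It also bears on Leray's problem, which asks for a flow through a distorted channel that tends to the Poiseuille flow in the straight outlets. This problem is open for large flux. By part (2), a solution which satisfies \eqref{between} far out in the outlets solves it. Thus a solution can fail to do so only by having backflow arbitrarily far away. In particular, after reflection across $y=1$, every flow in Theorem \ref{th2} tends to the Poiseuille flow downstream.
\end{remark}

\begin{remark}
We state plainly what is not proved. We do not prove that \eqref{NS} has attached solutions for small $\nu$, although computed entry flows such as those of \cite{WL} show no backflow. Theorems \ref{th1} and \ref{th2} say that every solution either has backflow or obeys the laminar laws. For a finite plate we obtain the order of the drag, but not the constant. The exponent $\gamma$ is not meant to be sharp.
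\end{remark}

\subsection{Some known results}
For the steady Prandtl equation we refer to \cite{OS}. Serrin \cite{Se} proved that its solutions approach the Blasius profile downstream.

For the Navier-Stokes equations, Guo and Nguyen \cite{GN} justified the Prandtl expansion over a moving plate. With a wall at rest, G\'erard-Varet and Maekawa \cite{GM} proved the stability of forced shear layers of small period, and \cite{CWZ} replaced the small period by a spectral condition. Guo and Iyer \cite{GI} treated layers including that of Blasius on a short interval. Gao and Zhang \cite{GZ} allowed any finite length for concave layers. Iyer and Masmoudi \cite{IM} obtained a result global in $x$ near the Blasius flow. Recent extensions include axisymmetric flows \cite{GLMZ} and walls with suction \cite{MWWWW}.

The works \cite{GI,GZ,IM} are the closest to Theorem \ref{th2}. They construct one solution near an approximate one, from inflow data which already contain the boundary layer, and so they do not include the leading edge. They prove existence, which we do not. On the other hand, Theorem \ref{th2} applies to all attached solutions, and the layer is created by the edge.

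Without hypotheses on the flow, the background method bounds the drag of a plate only by a constant \cite{KG}. Gui, Xie and Xu \cite{GXX} study which Euler flows can arise as strong limits of steady viscous flows. Here the convergence is part of the conclusion.

Leray's problem was solved for small flux by Amick \cite{Am} and by Ladyzhenskaya and Solonnikov \cite{LS}. The latter also constructed solutions for any flux, without identifying their limit. For large flux, the invertibility of the linearization at the Poiseuille flow and the local uniqueness of this flow were studied in \cite{Ra,SWX,GGKRS}. We know of no earlier uniqueness theorem at all Reynolds numbers under a sign condition alone. Theorem \ref{th3} may be viewed as a viscous counterpart of the theorem of Hamel and Nadirashvili \cite{HN} on Euler flows in a strip without stagnation points.

\subsection{Sketch of the proof}
Let $\psi$ be the stream function of $u$, and let $\Psi(x,z)$ be that of the laminar flow, with $U=\Psi_z$. Define $\sigma$ by
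\[
\psi(x,y)=\Psi\big(x,\sigma(x,y)\big).
\]
Thus $\sigma$ is the height which the streamline through $(x,y)$ would have in the laminar flow. We multiply the vorticity equation by $\sigma-y$.

To first order, $\sigma-y$ equals $(\psi-\Psi)/U$. Quotients of this kind are the basic multipliers in the linear estimates of \cite{GN,GI,GZ}. The new point is that the nonlinear multiplier keeps its good sign for perturbations of any size. There are three reasons.
\begin{enumerate}
\item Since $\sigma$ is a function of $x$ and $\psi$, the convection term can be computed exactly. It gives the relative energy $\int u_1|u-Ue_1|^2/U\,dy$, where $U$ is evaluated at $(x,\sigma)$.
\item The viscous term gives a positive Hessian term, a quartic term which is positive because $U$ is concave, and the wall term $\frac23\tau^{3/2}\tau_B^{-1/2}$ (Section 3). The algebra is that of the entropy estimates for the thin film equation in \cite{DGG}.
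\item What remains, in the bulk and on the wall, reduces to the inequality $(t-1)^2(2t+1)\ge0$ for $t\ge0$.
\end{enumerate}
This proves Theorem \ref{th3} directly (Section 6).

For the plate we also need a priori bounds, and we must show that the leading edge carries no appreciable drag. The energy estimate of Section 2 bounds the dissipation by the friction. In Section 4, the multiplier $\sqrt{2\psi}$ bounds the friction on each interval by the power $\frac23$ of the dissipation. These two bounds close, and no description of the flow near the edges is required. Theorem \ref{th2} is proved in Section 5.

Integrals of functions of $(x,y)$ are over $S$, and integrals of functions of $x$ are over $\R$, unless a domain is indicated. We extend $\tau$ by zero outside $(0,\ell)$. For an interval $I$, we denote by $kI$ the concentric interval of length $k|I|$.

\section{Basic identities and the energy estimate}

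In this section $u$ is an attached solution of \eqref{NS} and $\nu\le1$. We write
\[
u=(\psi_y,-\psi_x),\qquad \psi(x,0)=0,\qquad\psi(x,1)=1,\qquad \om=\Delta\psi,\qquad\phi=y-\psi .
\]
Then $0\le\psi\le1$ and $\tau\ge0$. The vorticity solves $u\cdot\na\om=\nu\Delta\om$. It equals $\tau$ on $P$ and vanishes on $\pa S\setminus\overline P$.

\subsection{The vorticity equation}
Set
\[
T(f)=\int\om\,u\cdot\na f,\qquad B(f)=-\int\na\om\cdot\na f .
\]
If $f$ is Lipschitz, vanishes on $\pa S$, and has compact support avoiding the edges, then
\begin{equation}\label{weak}
T(f)+\nu B(f)=0 .
\end{equation}
For smooth $f$ with such a support, whether or not it vanishes on $\pa S$,
\begin{equation}\label{Bf}
B(f)=\int\om\Delta f+\int\tau f_y(x,0)\,dx .
\end{equation}

We also use \eqref{weak} and \eqref{Bf} when $f=a\psi+by$, with $a,b$ smooth, and the support contains an edge. To justify this, cut $f$ off in the half-disk $D_\rho$ of radius $\rho$ about the edge. Since $u=0$ on $P$, the Poincar\'e inequality gives $\|u\|_{L^2(D_\rho)}=O(\rho)$. Hence $\|\na f\|_{L^2(D_\rho)}=O(\rho)$ and $\|f\|_{L^2(D_\rho)}=O(\rho^2)$. The terms in which a derivative falls on the cut-off are therefore $O(\|\om\|_{L^2(D_\rho)})$, and they tend to zero. Taking $f=y$ near the edge shows that $\tau$ is locally integrable.

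Incompressibility gives
\begin{equation}\label{lamb}
\om u_1=\tfrac12\pa_y(u_1^2-u_2^2)-\pa_x(u_1u_2),\qquad
\om u_2=\pa_y(u_1u_2)+\tfrac12\pa_x(u_1^2-u_2^2).
\end{equation}
We record two consequences, for test functions with compact support in $x$. If $f$ is smooth and $f_xu_1=0$ on $\pa S$, then
\begin{equation}\label{Tf}
T(f)=\int u_1u_2(f_{xx}-f_{yy})-(u_1^2-u_2^2)f_{xy}.
\end{equation}
If $K=K(x,s)$ is such that $K(x,\psi)$ is Lipschitz and $K(x,\psi)u_1=0$ on $\pa S$, then
\begin{equation}\label{TK}
\int\om u_1K(x,\psi)=\int u_1u_2K_x(x,\psi)-\frac12\int K_s(x,\psi)\,u_1|u|^2 .
\end{equation}

For $R\ge20$ we introduce the weights
\[
m(x)=\frac1{1+e^{x/R}},\qquad n=-m'=\frac{m(1-m)}R .
\]
They satisfy $0<n\le m/R$ and $|n'|\le n/R$. By \eqref{growth} and the Poincar\'e inequality, $u-e_1\in H^1(S\cap\{x<0\})$, and local norms of $u$ grow at most polynomially as $x\to+\infty$. So $m$ may be used in place of a compactly supported cut-off.

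\begin{lemma}\label{sign}
We have $\om\ge0$ and $0\le\psi\le y$. Moreover, $\int_{D_\rho}|u|^2\le C\rho^2$ for every half-disk $D_\rho$ centered on $\{y=0\}$ with $\rho\le\frac12$.
\end{lemma}

\begin{proof}
The function $\om_-=\max(-\om,0)$ is a subsolution which vanishes on $\pa S$. Approximating it by smooth convex functions of $\om$, we obtain $\int\om_-(u\cdot\na g+\nu\Delta g)\ge0$ for all $g\ge0$ with compact support avoiding the edges. By the cut-off argument above we may take $g=m\psi$. This gives
\[
\nu\int m\om_-^2\le\int\om_-\big(-n\psi u_1+2\nu nu_2-\nu n'\psi\big).
\]
The first term on the right is nonpositive. Hence, by \eqref{growth},
\[
\int m\om_-^2\le\frac C{R^2}\int m(1-m)^2(1+u_2^2)\le \frac{C(1+C_u)}R .
\]
Letting $R\to\infty$ gives $\om_-=0$.

Thus $\phi$ is bounded, superharmonic and zero on $\pa S$, so $\phi\ge0$. The last assertion is the Caccioppoli inequality for the subharmonic function $\psi$, which satisfies $0\le\psi\le y$.
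\end{proof}

\subsection{The energy estimate}
Define
\[
E(x)=\int_0^1u_1|u-e_1|^2dy,\qquad E_+(x)=\int_0^1u_1(u_1-1)_+^2dy,\qquad W(x)=\int_0^1u_2^2\,dy .
\]
For each $x$, the measure $u_1\,dy$ is a probability measure on $(0,1)$, and $\phi=\int_y^1(u_1-1)\,dy'$. Therefore
\begin{equation}\label{phi}
0\le\phi\le\min(1,E_+^{1/2}),\qquad\int_0^1u_1^2\,dy\le1+E_+^{1/2}.
\end{equation}
It follows that $\int_0^1\phi^2u_1^2\,dy\le2E_+$, and so
\begin{equation}\label{cross}
\Big|\int n'\phi u_1u_2\Big|\le\frac1R\int n(E_++W)\,dx .
\end{equation}

\begin{proposition}\label{energy}
We have
\begin{align}
T(-m\phi)&=\int n\Big(\frac12E+W\Big)dx+\int n'\phi u_1u_2,\label{T0}\\
B(-m\phi)&=\int m\om^2-\int m\tau\,dx+\int\om(2nu_2+n'\phi),\label{B0}
\end{align}
and
\begin{equation}\label{en}
\nu\int m|\na u|^2+\int n(E+W)\,dx\le4\nu\int m\tau\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Note that $\phi_x=u_2$, $\phi_y=1-u_1$ and $u\cdot\na(-m\phi)=n\phi u_1-mu_2$. By \eqref{lamb},
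\begin{align*}
\int n\phi\,\om u_1&=-\frac12\int n(1-u_1)(u_1^2-u_2^2)+\int u_1u_2(n'\phi+nu_2),\\
-\int m\,\om u_2&=-\frac12\int n(u_1^2-u_2^2-1).
\end{align*}
Adding these and using $\int_0^1u_1dy=1$, we get \eqref{T0}. Identity \eqref{B0} follows from \eqref{Bf}. By \eqref{phi}, its last term satisfies
\[
\Big|\int\om(2nu_2+n'\phi)\Big|\le\frac12\int m\om^2+\frac4R\int n(E_++W)\,dx .
\]
Now \eqref{weak}, \eqref{cross} and $R\ge20$ give
\[
\frac\nu2\int m\om^2+\frac14\int n(E+W)\,dx\le\nu\int m\tau\,dx .
\]
Finally, $|\na u|^2=\om^2-2\det\na u$. Since $u_2=0$ on $\pa S$,
\[
\Big|\int m\det\na u\Big|=\Big|\int nu_2\pa_yu_1\Big|\le\frac1R\int m|\na u|^2 .
\]
Thus $\int m|\na u|^2\le2\int m\om^2$, which proves \eqref{en}.
\end{proof}

\section{A nonlinear multiplier}

Let $J_0$ be a compact interval. We treat two cases together.
\begin{itemize}
\item[(a)] $u$ is an attached solution of \eqref{NS} and $J_0\subset(0,\ell)$. The reference stream function $\Psi(x,z)$ is smooth for $z\ge0$ and satisfies $\Psi=\Psi_z=0<\Psi_{zz}$ at $z=0$, and $\Psi_{zz}\ge0$ everywhere. We put $\Sigma=\{y=0\}$.
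\item[(b)] $u$ is as in Theorem \ref{th3}, $J_0\subset J$, and $\Psi=3z^2-2z^3$ for $0\le z\le1$. We put $\Sigma=\{y=0\}\cup\{y=1\}$.
\end{itemize}
In both cases $0\le\psi\le1$, and $0<\psi<1$ almost everywhere by analyticity.

Let $U=\Psi_z$, let $H(x,\cdot)$ be the inverse function of $\Psi(x,\cdot)$, and let $G=H_s$. Set $\sigma=H(x,\psi)$. From now on $H$, $G$ and their derivatives are evaluated at $(x,\psi)$, while $U$ and its derivatives are evaluated at $(x,\sigma)$. Thus $G=1/U$ and $G_s=-U_zG^3$. Define
\begin{gather*}
q=\frac{\na\psi}U,\qquad A=\na^2\psi-U_z\,q\otimes q,\qquad\cA=\frac{(\tr A)^2+2|A|^2}{3U},\\
V=G(\om I-\na^2\psi)\na\psi-\tfrac12G_s|\na\psi|^2\na\psi=(\om I-\na^2\psi)q+\tfrac12U_z|q|^2q .
\end{gather*}
Let $\dot V$ be given by the first formula for $V$, with $G$ replaced by $G_x$. Note that $\na\sigma=q+H_xe_1$ and $\pa_yq_2=A_{22}/U$.

\begin{lemma}\label{key}
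The function $\sigma$ is Lipschitz on $J_0\times[0,1]$. Let $\chi\ge0$ be smooth and supported in $J_0\times[0,1]$, with $\chi_y=0$ at $y=0,1$. Then $\int\chi\cA<\infty$ and
\begin{equation}\label{keyineq}
B(\chi\sigma)\ge\int\chi\Big(\cA-\frac13U_{zz}|q|^4\Big)+\frac23\int_\Sigma\chi\frac{|\om|^{3/2}}{|U_z|^{1/2}}\,dx+\int\cR,
\end{equation}
where
\[
\cR=\om\big[2\na\chi\cdot\na\sigma+\sigma\Delta\chi+\chi(2G_x\psi_x+H_{xx})\big]-\tfrac23\big(\na\chi\cdot V+\chi\dot V_1\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. A pointwise identity.}
We work where $0<\psi<1$. Suppose first that $\Psi$ does not depend on $x$. Then $\na q=A/U$ and $\na U_z=U_{zz}q$. The matrix $\om I-\na^2\psi$ is divergence free. Using $\na^2\psi=A+U_zq\otimes q$, we find
\begin{align*}
\dv\big((\om I-\na^2\psi)q\big)&=U^{-1}\big((\tr A)^2-|A|^2+U_z|q|^2\tr A-U_zAq\cdot q\big),\\
\dv\big(\tfrac12U_z|q|^2q\big)&=\tfrac12U_{zz}|q|^4+U^{-1}U_z\big(Aq\cdot q+\tfrac12|q|^2\tr A\big).
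\end{align*}
Since $\om=\tr A+U_z|q|^2$, it follows that
\begin{equation}\label{boch}
\om\,\frac{\tr A}U=\cA-\frac13U_{zz}|q|^4+\frac23(\dv V-\dot V_1),
\end{equation}
with $\dot V=0$. If $\Psi$ depends on $x$, the only additional term in $\dv V$ is $\dot V_1$, so \eqref{boch} holds in general. We also have
\[
\Delta\sigma=\frac{\tr A}U+2G_x\psi_x+H_{xx}.
\]

\textbf{Step 2. Regularization.}
Let $\psi_\ep=\ep+(1-2\ep)\psi$, and mark with the index $\ep$ the quantities built from $\psi_\ep$. They are smooth up to the walls.

On $\Sigma$ we have $q_\ep=0$, hence $V_\ep=0$ and $\pa_y(\chi\sigma_\ep)=0$. In case (a), on $y=1$ we have $\om=\psi_x=\psi_{xx}=0$, so that the second component of $V_\ep$ equals $\frac12U_z|q_\ep|^3\ge0$. Integrating by parts and using \eqref{boch}, we obtain
\begin{equation}\label{reg}
(1-2\ep)B(\chi\sigma_\ep)=\int\om_\ep\Delta(\chi\sigma_\ep)\ge\int\chi\Big(\cA_\ep-\frac13U_{zz}|q_\ep|^4\Big)+\int\cR_\ep .
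\end{equation}

Extended by zero below the wall, $\psi$ is a nonnegative $C^{1,1}$ function. Hence $|\na\psi|^2\le C\psi$ on $J_0\times[0,1]$, with $C$ depending on $u$. Near $s=0$, $H$ is a smooth function of $(x,\sqrt s)$, $U^2$ is comparable to $s$, and $|G_x|\le CG$, $|G_{xs}|\le CG^3$. In case (b) the same holds at the upper wall, with $1-\psi$ in place of $\psi$.

It follows that $q_\ep$, $\na\sigma_\ep$, $V_\ep$ and $\dot V_\ep$ are bounded uniformly in $\ep$, and they converge almost everywhere. Thus $\sigma$ is Lipschitz, and every term of \eqref{reg} except $\int\chi\cA_\ep$ passes to the limit.

\textbf{Step 3. The wall term.}
Fix $x$ with $\tau=\om(x,0)>0$, and put $\tau_0=\Psi_{zz}(x,0)$. At $y=\sqrt\ep\,Y$ we have, as $\ep\to0$,
\[
\frac{U^2}\ep\to\tau_0(2+\tau Y^2),\qquad\frac{\na\psi_\ep}{\sqrt\ep}\to\tau Ye_2,\qquad A_\ep\to\frac{2\tau}{2+\tau Y^2}\,e_2\otimes e_2 .
\]
By Fatou's lemma,
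\[
\liminf_{\ep\to0}\int_0^{\ep^{1/4}}\chi\cA_\ep\,dy\ge\chi(x,0)\int_0^\infty\frac{4\tau^2\,dY}{\tau_0^{1/2}(2+\tau Y^2)^{5/2}}=\frac23\chi(x,0)\frac{\tau^{3/2}}{\tau_0^{1/2}} .
\]
In case (b) the upper wall is treated in the same way. On the rest of the vertical segment, $\cA_\ep\to\cA$ almost everywhere. Since $\cA_\ep\ge0$, Fatou's lemma and \eqref{reg} give \eqref{keyineq}.
\end{proof}

\section{Estimates for the wall friction}

In this section $u$ is an attached solution of \eqref{NS} and $\nu$ is small. We set
\begin{equation}\label{g}
g=|\na^2\psi|+\frac{|\na\psi|^2}\psi .
\end{equation}

\subsection{A local estimate}

\begin{lemma}\label{local}
Let $I$ be a closed interval with $3I\subset(0,\ell)$ and $\nu^{3/4}\le|I|\le1$. Let $D=\nu^{-1/2}+\int_{3I\times(0,1)}|\na u|^2$. Then
\[
\nu\int_I\tau\,dx\le C\nu^{\frac56}|I|^{\frac16}D^{\frac23}.
\]
\end{lemma}

\begin{proof}
Let $h=(\nu|I|)^{1/2}$ and $\Omega=\{x\in2I,\ \psi<h\}$. Then $h^2|I|^{-3}\le D$, so Lemma \ref{LV} gives $\int_\Omega g^2\le CD$.

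We apply Lemma \ref{key} with $\Psi=z^2/2$. Thus $\sigma=\sqrt{2\psi}$, $U_z=1$, $|\na\sigma|\le g^{1/2}$ and $|V|\le Cg^{3/2}$. Take $\chi=\zeta(x)\kappa(\psi/h)$, where $\zeta$ is a cut-off equal to $1$ on $I$ and supported in $2I$, and $\kappa$ is a cut-off equal to $1$ near $0$ and supported in $[0,1)$. On $\Omega$,
\[
|\na\chi|\le C\big(|I|^{-1}+h^{-\frac12}g^{\frac12}\big),\qquad
\sigma|\Delta\chi|\le C\big(h^{\frac12}|I|^{-2}+|I|^{-1}g^{\frac12}+h^{-\frac12}g\big).
\]
Since $|\Omega|\le2|I|$ and $h^2|I|^{-3}\le D$, H\"older's inequality gives
\begin{align*}
\int|\cR|&\le C\int_\Omega\big(h^{-\frac12}g^2+|I|^{-1}g^{\frac32}+h^{\frac12}|I|^{-2}g\big)\\
&\le C\big(h^{-\frac12}D+|I|^{-\frac34}D^{\frac34}+h^{\frac12}|I|^{-\frac32}D^{\frac12}\big)\le Ch^{-\frac12}D .
\end{align*}

Next, $u\cdot\na(\chi\sigma)=\zeta'\kappa\sigma u_1$. We have $\int_\Omega u_1=2h|I|$ and $\int_\Omega u_1^4\le Ch^2D$. Since $u_1\ge0$, interpolation gives $\int_\Omega u_1^2\le C(h|I|)^{2/3}(h^2D)^{1/3}$. Therefore
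\[
|T(\chi\sigma)|\le Ch^{\frac76}|I|^{-\frac23}D^{\frac23}\le C\nu h^{-\frac12}D,
\]
where the last step uses $D\ge\nu^{-1/2}$ and $|I|\le1$.

The function $\chi\sigma$ vanishes on $\pa S$. So \eqref{weak} and \eqref{keyineq} yield $\int_I\tau^{3/2}dx\le Ch^{-1/2}D$. We conclude by H\"older's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

\begin{proposition}\label{apriori}
For each $R\ge20$ there is $C=C(R,\ell)$ such that
\begin{equation}\label{ap1}
\nu\int m|\na u|^2+\int n(E+W)\,dx+\nu\int m\tau\,dx\le C\sqrt\nu .
\end{equation}
Moreover, for $\nu^{3/4}\le x_0\le\min(1,\ell/2)$,
\begin{equation}\label{ap2}
\nu\int_0^{x_0}\tau\,dx\le C\sqrt\nu\,x_0^{1/6}.
\end{equation}
\end{proposition}

\begin{proof}
Let $d=1+\sqrt\nu\int m|\na u|^2$, which is finite by \eqref{growth}.

We first treat the part of the plate within distance $\rho=10\nu^{3/4}$ of an edge. Take $f=y\kappa$, where $\kappa\ge0$ equals $1$ in the half-disk $D_\rho$ about the edge and is supported in $D_{2\rho}$. Then $|\na^2f|\le C/\rho$. By \eqref{weak}, \eqref{Bf}, \eqref{Tf} and Lemma \ref{sign},
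\[
\nu\int\tau\kappa(x,0)\,dx\le\frac C\rho\int_{D_{2\rho}}\big(|u|^2+\nu|\om|\big)\le C\rho+C\nu\|\om\|_{L^2(D_{2\rho})}\le C\nu^{\frac34}d^{\frac12}.
\]

We cover the rest of the plate by intervals $I$ to which Lemma \ref{local} applies. We choose them with bounded overlap, and with $|I|$ comparable to the minimum of $1$ and the distance from $I$ to the edges. Let $m_I=\max_Im$. The quantity $D$ of Lemma \ref{local} is at most $C\nu^{-1/2}d/m_I$. Hence
\[
\nu\int m\tau\,dx\le C\nu^{\frac34}d^{\frac12}+C\sqrt\nu\,d^{\frac23}\sum_I|I|^{\frac16}m_I^{\frac13}\le C\sqrt\nu\,d^{\frac23}.
\]
By \eqref{en}, $d\le1+Cd^{2/3}$. So $d\le C$, and \eqref{ap1} follows. Summing only over the intervals which meet $(0,x_0)$ gives \eqref{ap2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The first estimate and the upper bound for the drag are contained in \eqref{ap1}. The second estimate follows because, by \eqref{phi},
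\[
\int_0^1(u_1-1)^2dy=\int_0^1u_1^2\,dy-1\le E^{1/2}.
\]
For $x\in(0,\ell)$, the function $u_1(x,\cdot)$ vanishes at $y=0$ and has mean $1$. So it takes all values in $[0,1]$, and
\[
\int_0^1\sqrt t\,(1-t)\,dt\le\int_0^1\sqrt{u_1}\,|u_1-1|\,|\pa_yu_1|\,dy\le\frac1{2\sqrt\nu}\Big(E(x)+\nu\int_0^1|\na u|^2dy\Big).
\]
Integrating over $(0,\ell)$ and using \eqref{en}, we obtain the lower bound for the drag.
\end{proof}

\section{Convergence to the Blasius layer}

In this section $\ell=\infty$, $R=20$, and $u$ is an attached solution of \eqref{NS} with $\nu$ small. We use the notation of Section 3 with
\[
\Psi(x,z)=\lambda F(z/\lambda),\qquad\lambda=\sqrt{\nu x}.
\]
The properties of this profile that we need are collected in Lemma \ref{blasius}. In particular, $0\le U\le1$ and $a:=-\nu U_{zz}\ge0$. For $x>0$, define
\[
\cE(x)=\int_0^1\frac{u_1|u-Ue_1|^2}U\,dy,\qquad t(x)=\Big(\frac{\tau}{\tau_B}\Big)^{1/2}.
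\]

We fix
\[
x_0=\nu^{3/26},\qquad\delta=x_0^{1/6}=x_0^{-2}\nu^{1/4}=\nu^{1/52}.
\]
Let $\zeta(x)=\zeta_1(x/x_0)^3$, where $\zeta_1$ is smooth and nondecreasing, equals $0$ on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. Put $\chi=m\zeta$.

\subsection{The relative energy estimate}

\begin{proposition}\label{rel}
We have
\[
\int n(\zeta\cE+W)\,dx+\nu\int\chi\cA+\nu\int\chi\tau_B(t-1)^2(2t+1)\,dx\le C\sqrt\nu\,\delta .
\]
\end{proposition}

\begin{proof}
We denote by $\cO$ any quantity bounded by $C\sqrt\nu\,\delta=Cx_0^{-2}\nu^{3/4}$.

\textbf{Step 1. A priori bounds and the test function.}
Let $\bar m=e^{-x/40}\mathbf 1_{\{x>x_0\}}$. On $\{x>x_0\}$ this weight dominates $m$ times any power of $1+x$. We apply Proposition \ref{apriori} with $R=40$, and Lemma \ref{LV} with $h=1$ on intervals of length comparable to $\min(1,x)$. Since $x_0^{-3}\le\nu^{-1/2}$, this and \eqref{phi} give
\begin{equation}\label{bounds}
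\int\bar mg^2\le C\nu^{-\frac12},\qquad\int\bar m(E+W)\,dx\le C\nu^{\frac12},\qquad\int\bar m|u|^2\le C,
\end{equation}
where $g$ is defined in \eqref{g}.

Let $\beta(x)=H(x,1)-1$, and take
\[
f=-m\phi+\chi\big(\sigma-(1+\beta)\psi\big).
\]
This function vanishes on $\pa S$, so $T(f)+\nu B(f)=0$. To be precise, we should first cut $\chi$ off at $x=L$. By \eqref{bounds} and the estimates below, the resulting terms tend to zero as $L\to\infty$, and we omit them.

\textbf{Step 2. The viscous term.}
By \eqref{B0} and \eqref{ap1},
\[
\nu B(-m\phi)=\nu\int m\om^2-\nu\int m\tau\,dx+\cO .
\]
By \eqref{Bf}, \eqref{bl1} and \eqref{bounds},
\[
\nu B\big(\chi(1+\beta)\psi\big)=\nu\int\chi\om^2+\cO .
\]

Next we apply Lemma \ref{key}. By \eqref{bl2},
\[
|q|+x|G_x\psi_x|\le C\big(|u|+\lambda^{\frac12}g^{\frac12}\big),\qquad|V|+x|\dot V|\le C\big(g|u|+\lambda^{\frac12}g^{\frac32}\big).
\]
Together with \eqref{bl1}, this gives
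\[
|\cR|\le Cx_0^{-2}\,\bar m\big(g(1+|u|)+\nu^{\frac14}g^{\frac32}\big).
\]
So $\nu\int|\cR|\le Cx_0^{-2}(\nu^{3/4}+\nu^{7/8})=\cO$ by \eqref{bounds}.

Finally, $\chi\le m$, and $\nu\int(m-\chi)\tau\,dx=\cO$ by \eqref{ap2}. We conclude that
\begin{equation}\label{visc}
\nu B(f)\ge\nu\int\chi\cA+\frac13\int\chi a|q|^4+\nu\int\chi\tau_B\Big(\frac23t^3-t^2\Big)dx+\cO .
\end{equation}

\textbf{Step 3. The convection term.}
We have $T(f)=T(-m\phi)+\int\om u_1K(x,\psi)$, where
\[
K(x,s)=\pa_x\big[\chi\,(H-s-\beta s)\big].
\]
This function vanishes at $s=0$ and $s=1$, so \eqref{TK} applies.

By \eqref{bl1}, $|K_x|\le Cx_0^{-2}\sqrt\nu\,\bar m$. Hence $\int u_1u_2K_x=\cO$ by \eqref{bounds}. By \eqref{bl3},
\[
K_s=\chi'(G-1)+\chi aG^3-(\chi\beta)'.
\]
The last term contributes $\cO$, because $\int(\chi\beta)'dx=0$ and
\[
\Big|\int_0^1u_1|u|^2dy-1\Big|\le E+2E^{1/2}.
\]
Recall that $q_2=u_1/U$ and $|q|=|u|/U$. Using \eqref{T0}, we obtain
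\begin{equation}\label{conv1}
\begin{split}
T(f)={}&\int n\Big(\frac12E+W\Big)dx+\int n'\phi u_1u_2-\frac12\int\chi a\,q_2|q|^2\\
&+\frac12\int(n\zeta-m\zeta')(G-1)u_1|u|^2+\cO .
\end{split}
\end{equation}

Expanding the squares, we find
\[
E+\int_0^1(G-1)u_1|u|^2dy=\cE+\theta,\qquad\theta(x):=\int_0^1u_1(1-U)\,dy=\int_0^1\Big(1-\frac1{G(x,s)}\Big)ds .
\]
The function $\theta$ depends only on the Blasius profile. By \eqref{bl3},
\begin{equation}\label{theta}
\theta'=\int_0^1a\,q_2\,dy=\int_0^{1+\beta}a\,dz=\nu\tau_B-\nu U_z(x,1+\beta)=\nu\tau_B+O(\nu).
\end{equation}
Since $\zeta'\ge0$ and $\theta\ge0$, integration by parts gives $\int n\zeta\theta\,dx\ge\int\chi\theta'dx$.

Because $U\le1$, we have $E_+\le\zeta\cE+(1-\zeta)E$. So \eqref{cross} allows us to absorb $\int n'\phi u_1u_2$, and \eqref{conv1} becomes
\begin{equation}\label{conv2}
T(f)\ge\frac14\int n(\zeta\cE+W)\,dx+\frac12\int\chi\theta'dx-\frac12\int\chi a\,q_2|q|^2-\mathcal I+\cO,
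\end{equation}
where $\mathcal I=\frac12\int m\zeta'(G-1)u_1|u|^2$.

\textbf{Step 4. Conclusion.}
Set
\[
\Theta(q)=\frac13|q|^4-\frac12q_2|q|^2+\frac16q_2 .
\]
Since $q_2\ge0$, Lemma \ref{elem} gives $\Theta(q)\ge0$. We add \eqref{visc} and \eqref{conv2}. By \eqref{theta},
\[
\frac12\int\chi\theta'dx-\frac16\int\chi a\,q_2=\frac\nu3\int\chi\tau_B\,dx+\cO .
\]
Also $\frac23t^3-t^2+\frac13=\frac13(t-1)^2(2t+1)$. Therefore
\[
\frac14\int n(\zeta\cE+W)\,dx+\nu\int\chi\cA+\int\chi a\Theta(q)+\frac\nu3\int\chi\tau_B(t-1)^2(2t+1)\,dx\le\mathcal I+\cO .
\]

It remains to estimate $\mathcal I$, whose integrand is supported in $x_0\le x\le2x_0$. There $x\zeta'\le C\zeta^{2/3}$. By \eqref{bl3} and Lemma \ref{elem},
\[
\tfrac12\zeta'(G-1)u_1|u|^2=\tfrac12\zeta'U^2(1-U)\,q_2|q|^2\le C\zeta^{\frac23}a\,q_2|q|^2\le\zeta a\Theta(q)+Ca\,q_2 .
\]
Using \eqref{theta} once more, we get $\mathcal I\le\int\chi a\Theta(q)+C\sqrt{\nu x_0}$. Since $\sqrt{\nu x_0}=\cO$, the proposition follows.
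\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Constants may now depend on $X$.

\textbf{The wall shear.}
The bound for $u_2$ in \eqref{shear} is part of Proposition \ref{rel}. By \eqref{ap2}, $\nu\int_0^{2x_0}(\tau+\tau_B)\,dx\le C\sqrt\nu\,\delta$. On $(2x_0,X)$ we have $|\tau-\tau_B|=\tau_B|t-1|(t+1)$. By the Cauchy-Schwarz inequality, Proposition \ref{rel} and \eqref{ap1},
\[
\nu\int_{2x_0}^X|\tau-\tau_B|\,dx\le C(\sqrt\nu\,\delta)^{\frac12}\Big(\nu\int_0^X(\tau+\tau_B)\,dx\Big)^{\frac12}\le C\sqrt\nu\,\delta^{\frac12}.
\]
This proves \eqref{shear}.

\textbf{The profile.}
Write $r=q_2=\sigma_y$, so that $u_1=rU(x,\sigma)$. We have $\cA\ge\frac23Ur_y^2$ and $\cE\ge\int_0^1U^2r(r-1)^2dy$. By Proposition \ref{rel}, all $x\in[X^{-1},X]$ outside a set of measure $C\delta^{1/2}$ satisfy
\begin{equation}\label{good}
|t-1|^2+\nu^{\frac12}\int_0^1Ur_y^2\,dy+\nu^{-\frac12}\int_0^1U^2r(r-1)^2dy\le\delta^{\frac12}.
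\end{equation}
Fix such an $x$. Let $\delta_1=\delta^{1/4}|\log\nu|^{1/2}$ and $z_1=\sqrt\nu\,|\log\nu|$. We claim that $|r-1|\le C\delta_1$ for $0<y\le1$, and we check this in three ranges.

First, by \eqref{ap1} and the local regularity estimates for the Stokes system, $\|\psi\|_{C^3([X^{-1},X]\times[0,1])}\le C\nu^{-N}$ for some fixed $N\ge1$. Since $\tau$ is comparable to $\nu^{-1/2}$ at our point $x$, for $y\le y_0:=\nu^{N+1}$ we have
\[
u_1=\tau y\,(1+O(\nu)),\qquad\psi=\tfrac12\tau y^2(1+O(\nu)).
\]
Hence $\sigma=ty(1+O(\nu))$ and $r=t(1+O(\nu))$ in this range.

Second, for $y\ge y_0$ with $\sigma\le z_1$,
\[
|r^{\frac32}(y)-r^{\frac32}(y_0)|\le\frac32\Big(\int_0^1Ur_y^2\,dy\Big)^{\frac12}\Big(\int_{\sigma(y_0)}^{z_1}\frac{dz}{U(x,z)}\Big)^{\frac12}\le C\delta_1 .
\]
Here we used \eqref{good} and $U(x,z)\ge C^{-1}\min(1,z/\sqrt\nu)$.

Third, where $\sigma\ge z_1$ we have $U\ge\frac12$. By \eqref{good} and the Cauchy-Schwarz inequality,
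\[
\int_{\{\sigma\ge z_1\}}\sqrt r\,|r-1|\,|r_y|\,dy\le C\delta^{\frac12}.
\]
The integrand is the absolute value of the derivative of $\int_1^r\sqrt s\,|s-1|\,ds$. So $|r-1|\le C\delta_1$ in this range too, and the claim is proved.

Integrating the claim gives $|\sigma-y|\le C\delta_1y$. Since $zU_z(x,z)$ is bounded, it follows that
\[
|u_1-U_B(x,y)|\le|r-1|+|U(x,\sigma)-U(x,y)|\le C\delta_1\le C\nu^{1/210}.
\]
This proves \eqref{profile} and completes the proof of Theorem \ref{th2}.\qed

\section{Uniqueness of the Poiseuille flow}

\begin{proof}[Proof of Theorem \ref{th3}]
Constants in this proof may depend on $\nu$. The identities \eqref{weak} and \eqref{lamb}--\eqref{TK} remain valid in the present setting.

We use case (b) of Section 3. Then $U=6\sigma(1-\sigma)$, $U_{zz}=-12$, $|U_z|=6$ on $\Sigma$, and $q=\na\sigma$. Set
\[
\xi=\sigma-y,\qquad e=\frac{|A|^2}U+|\na\xi|^2+|\na\xi|^4 .
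\]
The function $\xi$ vanishes on both walls, and $|\xi|\le1$. Let $\zeta\in C_c^\infty(J)$ with $0\le\zeta\le1$, and put $\chi=\zeta^4$. We use \eqref{weak} with $f=\chi\xi$.

\textbf{Step 1. The viscous term.}
By \eqref{between}, $\om\ge0$ on $y=0$ and $\om\le0$ on $y=1$. Hence
\[
B(\chi y)=\int\om y\chi''+\int_\Sigma\chi|\om|\,dx .
\]
Write $|\om|=6t^2$ on $\Sigma$, with $t\ge0$. Lemma \ref{key} gives
\[
B(\chi\xi)\ge\int\chi\big(\cA+4|\na\sigma|^4\big)+\int_\Sigma\chi(4t^3-6t^2)\,dx+\int\Big(2\chi'\om\xi_x+\chi''\om\xi-\frac23\chi'V_1\Big).
\]
On each of the two walls, $4t^3-6t^2\ge-2$. Since $\int_0^1\xi_y\,dy=0$, Lemma \ref{elem} gives
\[
\int_0^1\big(|\na\sigma|^4-1\big)dy\ge\int_0^1\Big(|\na\xi|^2+\frac18|\na\xi|^4\Big)dy .
\]
So the first two integrals add up to at least $\frac12\int\chi e$.

For the last integral, note that
\[
\om=\tr A+U_z|q|^2,\qquad V_1=A_{22}\xi_x-A_{12}q_2+\tfrac12U_z|q|^2\xi_x .
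\]
Thus $|\om|\le C(1+e^{1/2})$ and $|\om\xi_x|+|V_1|\le C(e^{1/2}+e^{3/4})$.

\textbf{Step 2. The convection term.}
We apply \eqref{TK} with $K=\chi'H$, and \eqref{Tf} to $\chi y$. This gives
\[
T(\chi\xi)=\int\chi'\Big(u_1^2-u_2^2-\frac12Gu_1|u|^2\Big)+\int\chi''\xi u_1u_2 .
\]
Since $u=U(\sigma_y,-\xi_x)$, we have
\[
u_1^2-\frac12Gu_1|u|^2=\frac12U^2\sigma_y\big(1-|\na\xi|^2\big).
\]
The integral $\int_0^1U^2\sigma_y\,dy$ does not depend on $x$, so it contributes nothing against $\chi'$. Hence
\[
|T(\chi\xi)|\le C\int|\chi'|\big(e^{\frac12}+e^{\frac34}\big)+C\int|\chi''|\big(1+e^{\frac12}\big).
\]

\textbf{Step 3. Conclusion.}
By \eqref{weak} and the two previous steps,
\[
\int\zeta^4e\le C\int\zeta^3|\zeta'|\big(e^{\frac12}+e^{\frac34}\big)+C\int\zeta^2\big(|\zeta'|^2+|\zeta''|\big)\big(1+e^{\frac12}\big).
\]
The left side is finite by Lemma \ref{key}. Young's inequality now yields
\begin{equation}\label{liou}
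\int\zeta^4e\le C\int\big(|\zeta'|^2+|\zeta'|^4+|\zeta''|+|\zeta''|^2\big)dx .
\end{equation}

If $J=\R$, take $\zeta=\zeta_1(x/L)$, where $\zeta_1$ is a fixed cut-off equal to $1$ near $0$. The right side of \eqref{liou} is $O(1/L)$. So $\xi=0$, which means $u=u_P$.

If $J$ is a half-line, take $\zeta=1$ for $1\le|x|\le L$, with transitions of length at most one at both ends. Letting $L\to\infty$ gives $\int_{|x|>1}e\le C$. We have $\na^2\psi=A+U_z\na\sigma\otimes\na\sigma$, and therefore
\[
|\na(u-u_P)|\le C\big(|A|+|\xi|+|\na\xi|+|\na\xi|^2\big).
\]
The Poincar\'e inequality in $y$, applied to $\xi$ and to $u-u_P$, completes the proof.
\end{proof}

\appendix

\section{Some basic inequalities}

The first lemma is a local form of the inequality of Lions and Villani \cite{LV} for the square root of a nonnegative function.

\begin{lemma}\label{LV}
Let $\psi\ge0$ be smooth on $3I\times[0,1]$, with $\na\psi=0$ on $y=0$ and $\psi=1$ on $y=1$. Then, for $0<h\le1$,
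\[
\int_{\{x\in2I,\ 0<\psi<h\}}\frac{|\na\psi|^4}{\psi^2}\le C\int_{3I\times(0,1)}|\na^2\psi|^2+C\frac{h^2}{|I|^3}.
\]
\end{lemma}

\begin{proof}
Let $\zeta(x)$ be a cut-off equal to $1$ on $2I$ and supported in $3I$. Put $s=\psi+\ep$ and $k=(1/s-1/h)_+$. Since $k\na\psi$ vanishes on both walls,
\begin{align*}
\int_{\{s<h\}}\zeta^4\frac{|\na\psi|^4}{s^2}&=\int k\,\dv\big(\zeta^4|\na\psi|^2\na\psi\big)\\
&\le C\int_{\{s<h\}}\Big(\zeta^4\frac{|\na\psi|^2}s|\na^2\psi|+\zeta^3\frac{|\na\psi|^3}{s^{3/2}}\,h^{\frac12}|\zeta'|\Big).
\end{align*}
We apply Young's inequality and let $\ep\to0$.
\end{proof}

\begin{lemma}\label{elem}
Let $q\in\R^2$ and $\Theta(q)=\frac13|q|^4-\frac12q_2|q|^2+\frac16q_2$.
\begin{enumerate}
\item If $q_2\ge0$, then $\Theta(q)\ge0$. Moreover, for each $M>0$ there is $C_M$ such that $M\zeta^{2/3}q_2|q|^2\le\zeta\Theta(q)+C_Mq_2$ for all $\zeta\in[0,1]$.
\item For every $q$, $\ |q|^4-1-4(q_2-1)\ge|q-e_2|^2+\frac18|q-e_2|^4$.
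\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $|q|=b$, $\Theta$ is affine in $q_2\in[0,b]$. It is nonnegative at $q_2=0$, and it equals $\frac16b(b-1)^2(2b+1)$ at $q_2=b$. Hence $\Theta\ge0$.

The second inequality in (1) is clear if $|q|\le3$. If $|q|\ge3$, then $\Theta\ge\frac16|q|^4\ge\frac16q_2|q|^3$, and it follows from Young's inequality.

For (2), put $v=q-e_2$. The left side equals $2|v|^2+(2v_2+|v|^2)^2$, and
\[
(2v_2+|v|^2)^2\ge\tfrac14(2v_2+|v|^2)^2\ge\tfrac18|v|^4-|v|^2 .\qedhere
\]
\end{proof}

\section{Some estimates of the Blasius profile}

The Blasius function exists and is unique \cite{We}. It satisfies
\[
F''(\eta)=F''(0)\exp\Big(-\frac12\int_0^\eta F\Big)>0 .
\]
Hence $0\le F'<1$, the derivatives of $F'$ have Gaussian decay, and $1-F'\le CF''$.

\begin{lemma}\label{blasius}
Let $\Psi=\lambda F(z/\lambda)$ with $\lambda=\sqrt{\nu x}$, and let $U,H,G$ be as in Section 3. For $x>0$ and $s>0$,
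\begin{gather}
|H-s|+x|H_x|+x^2|H_{xx}|\le C\lambda,\label{bl1}\\
G+x|G_x|\le C\big(1+\lambda^{\frac12}s^{-\frac12}\big),\qquad|G_s|+x|G_{xs}|\le C\lambda^{\frac12}s^{-\frac32}.\label{bl2}
\end{gather}
Moreover, $a=-\nu U_{zz}$ satisfies
\begin{equation}\label{bl3}
a=\frac{FF''}{2x}\ge0,\qquad G_x=aG^3,\qquad U^2(1-U)\le Cxa,
\end{equation}
where $F$ is evaluated at $\eta=z/\lambda=F^{-1}(s/\lambda)$.
\end{lemma}

\begin{proof}
We have $H=s+\lambda k(s/\lambda)$, where $k(t)=F^{-1}(t)-t$. Near $t=0$, $k$ is a smooth function of $\sqrt t$ with $k(0)=0$. As $t\to\infty$, $k$ tends to a constant and its derivatives decay faster than any power. Since $x\pa_x=\frac12\lambda\pa_\lambda$, this gives \eqref{bl1} and \eqref{bl2}.

The formula for $a$ is the Blasius equation. At fixed $s$ we have $\pa_x\eta=-F/(2xF')$, and $G=1/F'(\eta)$. Hence $G_x=FF''/(2xF'^3)=aG^3$. Finally, $F'^2(1-F')\le CFF''$, because $F'^2\le CF$ and $1-F'\le CF''$.
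\end{proof}

\end{document}
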